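# Gage's inequality in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract**

For a suitably centered planar convex body, Gage's inequality bounds the boundary integral of the squared support function by the product of perimeter and area, divided by $\pi$. It implies that curve shortening lowers the isoperimetric ratio, and its two-body form is the step through which the log-Minkowski inequality was first proved in the plane. The log-Minkowski inequality has recently been established in all dimensions, by an infinitesimal argument that bypasses this step. We consider whether Gage's stronger inequality also holds beyond the plane.

Here, we show that it holds in every dimension, for any two convex bodies with centroid at the origin. The proof couples two log-concave laws by running two stochastic localizations on the same noise, with gains set by a matrix geometric mean. This turns a known quadratic matrix estimate into a global, nonlinear comparison. We then show that cone-volume measures are ordered by every operator monotone function, that the resulting range of exponents is optimal, and that the Gauss curvature flow lowers the ratio of mean width to volume radius in every dimension.

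## 1 Introduction

A recurring task in convex geometry is to compare two bodies through the measures that their boundaries induce on the sphere. Write $h_K$, $S_K$ and $|K|$ for the support function, the surface area measure and the volume of a convex body $K\subset\mathbb R^n$. We consider the inequality

$$
\frac1{|K|}\int_{S^{n-1}}\frac{h_K^2}{h_L}\,dS_K\;\le\;\frac1{|L|}\int_{S^{n-1}}h_K\,dS_L . \tag{1}
$$

When $n=2$ and $L$ is the unit disc, Equation 1 reads $\int_{\partial K}h^2\,ds\le\text{perimeter}\times\text{area}/\pi$, which is the inequality of Gage (1983). For origin-symmetric planar bodies it holds with any $L$ (Gage, 1993; Böröczky, Lutwak, Yang and Zhang, 2012). To our knowledge, it has remained open whether Equation 1 holds for $n\ge3$, even for origin-symmetric bodies.

Two features make the question hard. First, the planar proofs rest on Bonnesen's inequality for the quadratic Steiner polynomial, a tool specific to the plane. Second, Equation 1 is a derivative form of the log-Minkowski inequality, and implies it by integration. The latter follows from a concavity property that can be checked one body at a time. Equation 1 involves two bodies that may be far apart, and it is an endpoint: raising the ratio $h_K/h_L$ to any higher power gives a false statement.

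In this paper, we prove Equation 1 for all $n$ and all $K,L$ with centroid at the origin. In Section 2, we define boundary measures that allow an arbitrary interior origin, and we state the one deep result that we import. In Section 3, we construct a coupling of two log-concave laws and prove a functional form of the inequality (Theorem 5). In Section 4, we pass to convex bodies (Theorem 6) and derive consequences for cone-volume measures and for the Gauss curvature flow. Section 5 discusses the method and its limits.

### 1.1 Related work

Gage (1983) combined the planar inequality with Cauchy–Schwarz to bound the integral of squared curvature. Gage (1993) treated relative geometries, and Green and Osher (1999) extended the curvature bound to convex functions of the curvature. Böröczky, Lutwak, Yang and Zhang (2012) deduced the planar log-Minkowski inequality from Equation 1, and conjectured the log-Minkowski inequality in all dimensions. Xi and Leng (2016) treated non-symmetric planar bodies in dilation position.

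OpenAI (2026) proved that conjecture, and Liu, Sun and Xiong (2026) extended the result to centered bodies. Liu, Lu, Sun and Yang (2026) proved Dar's conjecture using a sharp matrix estimate, built on moment measures (Cordero-Erausquin and Klartag, 2015) and their Stein kernels (Fathi, 2019). We use their estimate as a black box, and we borrow their device of centering a body by an exponential tilt.

Stochastic localization is due to Eldan (2013); we use it with a control matrix, as in Lee and Vempala (2017). Couplings through a shared Brownian motion appear in Eldan, Mikulincer and Zhai (2020) and in Klartag and Lehec (2025). The new ingredients here are the choice of the two gains and the inequality that this choice produces.

## 2 Boundary measures and a matrix estimate

Let $\mathcal K$ be the class of convex bodies in $\mathbb R^n$ with the origin in their interior. For $K\in\mathcal K$, the function $\xi\mapsto\int_Ke^{\xi\cdot x}dx$ is strictly convex and coercive. Call its minimizer $\xi_K$, and set

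$$p_K(x)=e^{\xi_K\cdot x}\Big/\int_Ke^{\xi_K\cdot y}\,dy .$$

Then $p_K1_K$ is a probability density with mean zero. With $u(x)$ the outer unit normal, define a measure $\omega_K$ on $S^{n-1}$ by

$$
\int f\,d\omega_K=\frac1n\int_{\partial K}f(u(x))\,\big(x\cdot u(x)\big)\,p_K(x)\,d\mathcal H^{n-1}(x).
$$

The divergence theorem shows that $\omega_K$ has mass one. It is unchanged when $K$ is dilated. If $K$ is *centered*, meaning that its centroid is the origin, then $\xi_K=0$ and $\omega_K=h_KS_K/(n|K|)$ is the normalized cone-volume measure. For centered bodies, Equation 1 is therefore the same as

$$
\int\frac{h_K}{h_L}\,d\omega_K\;\le\;\int\frac{h_K}{h_L}\,d\omega_L . \tag{2}
$$

### 2.1 Two qualitative checks

Some centering is needed in Equation 1. For $K=[-s,t]$ and $L=[-1,1]$, it reads $(s^2+t^2)/(s+t)\le(s+t)/2$, which fails unless $s=t$. The tilt in $\omega_K$ corrects for this.

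There are also many equality cases. If $K=K_1\times K_2$ is centered and $L=sK_1\times tK_2$ with $s,t>0$, then $\omega_K=\omega_L$. A proof therefore cannot lose anything when different directions are rescaled by very different factors.

### 2.2 The matrix estimate

Let $\mathcal P$ be the class of smooth $V:\mathbb R^n\to\mathbb R$ with $\int e^{-V}=1$ and $\alpha I\preceq D^2V\preceq\beta I$ for some $0<\alpha\le\beta<\infty$. The following result is from Section 3 of Liu, Lu, Sun and Yang (2026); see their Proposition 3.2 and Equations 3.10 and 3.12.

**Theorem 1** (Liu, Lu, Sun and Yang, 2026). *Let $V\in\mathcal P$, and let $X\sim e^{-V}$ have mean zero and covariance $\Sigma$. Let $M$ be a matrix such that $M\Sigma$ is symmetric. There are a field $\tau$ of positive definite matrices, bounded above and below, and a square-integrable field $T$ of symmetric matrices, such that*

$$
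\mathbb E[f(X)\cdot X]=\mathbb E\operatorname{tr}(Df\,\tau),\qquad \mathbb E[f(X)\cdot MX]=\mathbb E\operatorname{tr}(Df\,T)
$$

*for every smooth Lipschitz $f:\mathbb R^n\to\mathbb R^n$, and*

$$
\mathbb E\operatorname{tr}\big(D^2V\,T\tau^{-1}T\big)\le\operatorname{tr}M^2 .
$$

We need it in a form where each convex summand of the potential carries its own constant.

**Lemma 2.** *Let $V_1,\dots,V_m$ be smooth convex functions. Let $C_0,C_1,C_2$ be symmetric matrices with $\begin{pmatrix}C_0&C_1\\C_1&C_2\end{pmatrix}\succeq0$. Suppose that $\mu=e^{-W}$, with $W\in\mathcal P$ and $D^2W=\sum_jD^2V_j+C_0$. Let $a$ and $\Sigma$ be the mean and covariance of $\mu$, and put $N_j=\int\nabla V_j(x)(x-a)^\top d\mu$. If $M\Sigma$ is symmetric, then for all real $r_1,\dots,r_m$,*

$$
\sum_j\big\{2r_j\operatorname{tr}(N_jM^\top)-r_j^2\operatorname{tr}N_j\big\}+2\operatorname{tr}(C_1M\Sigma)-\operatorname{tr}(C_2\Sigma)\le\operatorname{tr}M^2 .
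$$

*Proof.* Translate so that $a=0$, and apply Theorem 1 to $W$. Write $H_j=D^2V_j$, which is bounded. Expanding $\operatorname{tr}\big(H_j(T-r_j\tau)\tau^{-1}(T-r_j\tau)\big)\ge0$ gives

$$2r_j\operatorname{tr}(H_jT)-r_j^2\operatorname{tr}(H_j\tau)\le\operatorname{tr}(H_jT\tau^{-1}T).$$

Testing the block matrix on the block column $(T\tau^{-1/2};\,-\tau^{1/2})$ and taking the trace gives

$$2\operatorname{tr}(C_1T)-\operatorname{tr}(C_2\tau)\le\operatorname{tr}(C_0T\tau^{-1}T).$$

Add these inequalities and integrate against $\mu$. The right side is at most $\operatorname{tr}M^2$. On the left, use the two identities of Theorem 1 with $f=\nabla V_j$, $f=C_1x$ and $f=C_2x$. ∎

## 3 A coupling of two log-concave laws

Fix $V,U\in\mathcal P$, with common Hessian bounds $\alpha,\beta$, such that $e^{-V}$ and $e^{-U}$ have mean zero. Intuitively, we observe a sample from each law through one and the same Gaussian noise. At each instant, we choose the strengths of the two observations from the current posterior covariances.

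### 3.1 Two filters driven by one noise

For vectors $\theta,\eta$ and symmetric matrices $C_0,C_2\succ-\alpha I$, consider the probability measures

$$
\mu\propto e^{\theta\cdot x-\frac12x^\top C_0x-V(x)}dx,\qquad
\nu\propto e^{\eta\cdot y-\frac12y^\top C_2y-U(y)}dy .
$$

Let $a,\Sigma$ be the mean and covariance of $\mu$, and let $b,S$ be those of $\nu$. The Cramér–Rao inequality and the inequality of Brascamp and Lieb (1976) give

$$
C_0+\alpha I\preceq\Sigma^{-1}\preceq C_0+\beta I,\qquad C_2+\alpha I\preceq S^{-1}\preceq C_2+\beta I. \tag{3}
$$

Let $\Gamma$ be the geometric mean of $\Sigma^{-1}$ and $S^{-1}$, that is, the positive definite solution of $\Gamma\Sigma\Gamma=S^{-1}$. Define

$$
\Lambda=\Sigma\Gamma,\qquad P=\Gamma^{1/2},\qquad Q=\Gamma\Sigma\Gamma^{1/2}.
$$

The matrix $\Lambda$ is similar to $P\Sigma P$, so its eigenvalues are positive. For a polynomial $q$, the matrix $\Gamma q(\Lambda)=P\,q(P\Sigma P)\,P$ is symmetric. It is positive semidefinite when $q\ge0$ on these eigenvalues. Direct computation gives

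$$
\Lambda^2=\Sigma S^{-1},\qquad QQ^\top=\Gamma\Lambda^2,\qquad SQ=\Gamma^{-1/2},\qquad Q^\top SQ=P\Sigma P. \tag{4}
$$

Let $B_t$ be a standard Brownian motion in $\mathbb R^n$. Starting from $\theta=\eta=0$ and $C_0=C_2=0$, we solve

$$
\begin{aligned}
d\theta&=P\,dB+PP^\top a\,dt, & dC_0&=PP^\top dt,\\
d\eta&=Q\,dB+QQ^\top b\,dt, & dC_2&=QQ^\top dt.
\end{aligned}\tag{5}
$$

All the quantities above now depend on $t$, which we often omit. By Itô's formula, for continuous $f$ of polynomial growth,

$$
d\!\int\! f\,d\mu_t=\Big(\int\! f(x)(x-a)^\top d\mu_t\Big)P\,dB,\qquad
d\!\int\! f\,d\nu_t=\Big(\int\! f(y)(y-b)^\top d\nu_t\Big)Q\,dB. \tag{6}
$$

Together with Equation 4, this gives

$$
da=\Sigma P\,dB,\quad db=\Gamma^{-1/2}dB,\quad d\Sigma\simeq-\Sigma\Gamma\Sigma\,dt,\quad dS\simeq-\Gamma^{-1}dt, \tag{7}
$$

where $\simeq$ denotes equality up to the differential of a local martingale.

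### 3.2 Stability and convergence

The two filters sharpen at comparable rates along every path.

**Lemma 3.** *Let $\kappa=(2\beta/\alpha)^{1/2}$. Equation 5 has a solution for all $t\ge0$. The eigenvalues of $\Lambda_t$ lie in $[\kappa^{-1},\kappa]$, and*

$$\Sigma_t\preceq\alpha^{-1}e^{-t/\kappa}I,\qquad S_t\preceq\kappa^2\Sigma_t,\qquad\Gamma_t^{-1}\preceq\kappa\Sigma_t .$$

*The matrices $C_0,C_2,\Gamma$ are bounded by deterministic constants on bounded time intervals.*

*Proof.* The coefficients are smooth functions of the state, so there is a solution up to an explosion time. Consider

$$R=\kappa^2(C_0+\alpha I)-(C_2+\beta I),$$

which starts at $\beta I$. While $R\succeq0$, Equation 3 gives $S^{-1}\preceq\kappa^2\Sigma^{-1}$. The eigenvalues of $\Lambda$ are then at most $\kappa$, so $dR/dt=\Gamma(\kappa^2-\Lambda^2)\succeq0$. Hence $R\succeq\beta I$ at all times.

The same argument applies to $\kappa^2(C_2+\alpha I)-(C_0+\beta I)$, whose derivative is $\Gamma(\kappa^2\Lambda^2-I)$. It shows that $\Sigma^{-1}\preceq\kappa^2S^{-1}$, and that the eigenvalues of $\Lambda$ are at least $\kappa^{-1}$.

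It follows that $\kappa^{-1}\Sigma^{-1}\preceq\Gamma\preceq\kappa\Sigma^{-1}$. By Equation 3,

$$\kappa^{-1}(C_0+\alpha I)\preceq dC_0/dt\preceq\kappa(C_0+\beta I).$$

Thus $C_0+\alpha I\succeq\alpha e^{t/\kappa}I$ and $C_0+\beta I\preceq\beta e^{\kappa t}I$. Also $0\preceq C_2\preceq\kappa^2(C_0+\alpha I)$. This gives the stated bounds.

Finally, $a$ and $b$ are $\alpha^{-1}$-Lipschitz in $\theta$ and $\eta$, because their Jacobians are $\Sigma$ and $S$. On bounded time intervals, Equation 5 therefore has bounded noise coefficients and drifts of linear growth, and it does not explode. ∎

**Lemma 4.** *The means $a_t$ and $b_t$ converge in $L^2$ to random vectors $X\sim e^{-V}$ and $Y\sim e^{-U}$. For Lipschitz $f$, the processes $\int f\,d\mu_t$ and $\int f\,d\nu_t$ are $L^2$-bounded martingales with limits $f(X)$ and $f(Y)$.*

*Proof.* Let $f$ be 1-Lipschitz. By Cauchy–Schwarz, the squared norm of the first coefficient in Equation 6 is at most $\operatorname{Var}_{\mu_t}(f)\,\|P\Sigma P\|\le\kappa\operatorname{tr}\Sigma_t$. This decays exponentially, so $\int f\,d\mu_t$ is an $L^2$-bounded martingale. In particular, $a_t$ converges in $L^2$ to some $X$.

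Since $|\int f\,d\mu_t-f(a_t)|^2\le\operatorname{tr}\Sigma_t$, the limit of the martingale is $f(X)$. Taking expectations shows that $X\sim e^{-V}$. The argument for $\nu_t$ is identical, by the last identity in Equation 4. ∎

### 3.3 The coupling inequality

The pair $(X,Y)$ depends only on $V$ and $U$. It satisfies one inequality for each way of splitting $V$ into convex parts.

**Theorem 5.** *Let $(X,Y)$ be as in Lemma 4. If $V=\sum_{j=1}^mV_j$ with each $V_j$ smooth and convex, then for all real $r_1,\dots,r_m$,*

$$
\mathbb E\big[\nabla U(Y)\cdot X\big]\;\ge\;\sum_j\mathbb E\big[\nabla V_j(X)\cdot(2r_jX-r_j^2Y)\big].
$$

*Proof.* Let $\Delta$ be the left side minus the right side. We proceed in four steps.

*Step 1: covariations.* The gradients $\nabla V_j$ and $\nabla U$ are Lipschitz. Put $N_j=\int\nabla V_j(x)(x-a)^\top d\mu_t$. By Equation 6, the martingale $\int\nabla V_j\,d\mu_t$ has differential $N_jP\,dB$. Since $a_0=b_0=0$, Lemma 4 and Equation 7 give

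$$
\mathbb E[\nabla V_j(X)\cdot X]=\mathbb E\int_0^\infty\operatorname{tr}(N_j\Lambda^\top)\,dt,\qquad
\mathbb E[\nabla V_j(X)\cdot Y]=\mathbb E\int_0^\infty\operatorname{tr}N_j\,dt .
$$

Integration by parts gives $\int\nabla U(y)(y-b)^\top d\nu_t=I-C_2S$. So $\int\nabla U\,d\nu_t$ has differential $(I-C_2S)Q\,dB$. By Equation 4, its covariation with $a$ has rate

$$\operatorname{tr}\big((I-C_2S)QP\Sigma\big)=\operatorname{tr}\Lambda^2-\operatorname{tr}(C_2\Sigma).$$

Therefore $\Delta=\lim_{t\to\infty}\mathbb E\int_0^tJ_s\,ds$, where

$$
J=\operatorname{tr}\Lambda^2-\operatorname{tr}(C_2\Sigma)-\sum_j\big\{2r_j\operatorname{tr}(N_j\Lambda^\top)-r_j^2\operatorname{tr}N_j\big\}.
$$

*Step 2: a lower bound for $J$.* Define

$$C_k(t)=\int_0^t\Gamma_s\Lambda_s^k\,ds,\qquad k=0,1,2,3 .$$

For $k=0,2$ this agrees with Equation 5. For $k=0,1$, the block matrix with rows $(C_k,C_{k+1})$ and $(C_{k+1},C_{k+2})$ equals

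$$\int_0^t(I\;\;\Lambda_s)^\top\,\Gamma_s\Lambda_s^k\,(I\;\;\Lambda_s)\,ds,$$

so it is positive semidefinite.

Since $\Lambda\Sigma=\Sigma\Gamma\Sigma$ is symmetric, we can apply Lemma 2 to $\mu_t$ with $M=\Lambda$, using the block matrix for $k=0$. This yields

$$J\ge2\operatorname{tr}(C_1\Sigma\Gamma\Sigma)-2\operatorname{tr}(C_2\Sigma).$$

Testing the block matrix for $k=1$ on the block column $(\Sigma\Gamma^{1/2};\,-\Gamma^{-1/2})$ gives

$$2\operatorname{tr}(C_2\Sigma)\le\operatorname{tr}(C_1\Sigma\Gamma\Sigma)+\operatorname{tr}(C_3\Gamma^{-1}).$$

Hence

$$
J\ge\operatorname{tr}(C_1\Sigma\Gamma\Sigma)-\operatorname{tr}(C_3\Gamma^{-1}). \tag{8}
$$

*Step 3: the lower bound is a drift.* Let

$$\Phi_t=\operatorname{tr}(C_3S)-\operatorname{tr}(C_1\Sigma),\qquad\Phi_0=0.$$

The terms from differentiating $C_3$ and $C_1$ cancel, because $\Lambda^2S=\Sigma$ implies $\Gamma\Lambda^3S=\Gamma\Lambda\Sigma$. By Equation 7, the drift of $\Phi$ is exactly the right side of Equation 8. By Lemma 3, both $\Phi$ and its drift are bounded on bounded time intervals, so the local martingale part is a martingale. Thus

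$$
\mathbb E\int_0^tJ_s\,ds\ge\mathbb E\,\Phi_t. \tag{9}
$$

*Step 4: the terminal value.* Fix $t$. Diagonalizing $\Sigma^{1/2}\Gamma\Sigma^{1/2}$ gives a basis $f_1,\dots,f_n$ with $\Lambda f_i=\lambda_if_i$ and $\Sigma=\sum_if_if_i^\top$. In this basis,

$$
S=\sum_i\lambda_i^{-2}f_if_i^\top,\qquad\Gamma^{-1}=\sum_i\lambda_i^{-1}f_if_i^\top,\qquad\Sigma\Gamma\Sigma=\sum_i\lambda_if_if_i^\top .
$$

For any $\lambda>0$,

$$
\lambda^{-2}C_3-C_1-\lambda^{-1}C_2+\lambda C_0=\lambda^{-2}\int_0^t\Gamma_s(\Lambda_s-\lambda)^2(\Lambda_s+\lambda)\,ds\succeq0 .
$$

Take $\lambda=\lambda_i$, evaluate at $f_i$, and sum over $i$. This gives

$$\Phi_t\ge\operatorname{tr}(C_2\Gamma^{-1})-\operatorname{tr}(C_0\Sigma\Gamma\Sigma).$$

By Equation 3, $C_2\succeq S^{-1}-\beta I$ and $C_0\preceq\Sigma^{-1}$. Since $S^{-1}\Gamma^{-1}=\Gamma\Sigma$, Lemma 3 gives

$$
\Phi_t\ge-\beta\operatorname{tr}\Gamma^{-1}\ge-n\beta\kappa\alpha^{-1}e^{-t/\kappa}.
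$$

Letting $t\to\infty$ in Equation 9 proves that $\Delta\ge0$. ∎

## 4 Gage's inequality and its consequences

### 4.1 From log-concave laws to convex bodies

We apply Theorem 5 with one summand for each facet of $K$. The gradient of that summand concentrates on the facet, where its pairing with $Y$ is bounded by the support function of $L$.

**Theorem 6.** *Equation 2 holds for all $n\ge1$ and all $K,L\in\mathcal K$. In particular, Equation 1 holds for all convex bodies $K,L\subset\mathbb R^n$ with centroid at the origin.*

*Proof.* Suppose first that

$$K=\{x:v_j\cdot x\le1\text{ for all }j\},\qquad L=\{y:w_i\cdot y\le1\text{ for all }i\}$$

are polytopes, with one inequality for each facet. Put $q_j=n\,\omega_K(\{v_j/|v_j|\})$ and $q_i'=n\,\omega_L(\{w_i/|w_i|\})$. Since $h_K(v_j)=h_L(w_i)=1$, we must show that

$$
\sum_j\frac{q_j}{h_L(v_j)}\le\sum_iq_i'\,h_K(w_i). \tag{10}
$$

Let $g_k(s)=\log(1+e^{ks})$. This function is convex and has bounded second derivative. It satisfies $0\le g_k'\le k$ and $g_k(s)\ge\max(0,ks)$. Define

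$$
V^k(x)=\sum_jg_k(v_j\cdot x-1)+|x|^2/k-\xi_K\cdot x+c_k,
$$

where $c_k$ is chosen so that $V^k\in\mathcal P$. Define $U^k$ from $L$ in the same way. Let $\bar x_k,\bar y_k$ be the means of $e^{-V^k},e^{-U^k}$.

Apply Theorem 5 to the centered translates of these laws, and translate back to obtain a pair $(X_k,Y_k)$. Give the $j$-th facet term the constant $r_j=1/h_L(v_j)$, and give the rest of $V^k$ the constant $0$. Since $\mathbb E\nabla U^k(Y_k)=0$, we obtain

$$
\mathbb E[\nabla U^k(Y_k)\cdot X_k]\ge\sum_j\mathbb E\Big[g_k'(v_j\cdot X_k-1)\;v_j\cdot\big\{2r_j(X_k-\bar x_k)-r_j^2(Y_k-\bar y_k)\big\}\Big]. \tag{11}
$$

Appendix A shows that $\bar x_k\to0$, that $\mathbb E|X_k|^2$ stays bounded, and that

$$
\begin{gathered}
\mathbb E\,g_k(v_j\cdot X_k-1)\to0,\qquad\mathbb E\,g_k'(v_j\cdot X_k-1)\to q_j,\\
\mathbb E[g_k'(v_j\cdot X_k-1)\,v_j\cdot X_k]\to q_j .
\end{gathered}\tag{12}
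$$

The corresponding statements hold for $Y_k$.

The mixed terms can be bounded without knowing the coupling. For all $x$ and $w$,

$$w\cdot x\le h_K(w)\max_jv_j\cdot x\le h_K(w)\Big(1+k^{-1}\sum_jg_k(v_j\cdot x-1)\Big).$$

Since $0\le g_k'\le k$, Equation 12 gives

$$\limsup_k\mathbb E[g_k'(w_i\cdot Y_k-1)\,w_i\cdot X_k]\le q_i'h_K(w_i).$$

Exchanging the roles of the two bodies,

$$\limsup_k\mathbb E[g_k'(v_j\cdot X_k-1)\,v_j\cdot Y_k]\le q_jh_L(v_j).$$

The remaining part of the left side of Equation 11 is $(2/k)\,\mathbb E[X_k\cdot Y_k]-\xi_L\cdot\bar x_k$, which tends to zero. In the limit,

$$\sum_iq_i'h_K(w_i)\ge\sum_jq_j\big(2r_j-r_j^2h_L(v_j)\big),$$

and this is Equation 10.

For general $K$ and $L$, approximate both by polytopes in the Hausdorff metric. The ratio $h_K/h_L$ converges uniformly. The vector $\xi_K$ depends continuously on $K$, because it minimizes a strictly convex coercive function that does so locally uniformly. The image of $\mathcal H^{n-1}|_{\partial K}$ under $x\mapsto(x,u(x))$ is a support measure, and is weakly continuous in $K$ (Schneider, 2014, Section 4.2). Hence $\omega_K$ is weakly continuous, and Equation 2 passes to the limit. ∎

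Theorem 6 strengthens the log-Minkowski inequality, by the argument that Böröczky, Lutwak, Yang and Zhang (2012) used in the plane. For origin-symmetric $K$ and $L$, apply it to $K$ and $L+tK$. It says that

$$t\longmapsto\frac1n\log\frac{|L+tK|}{|K|}-\int\log\frac{h_{L+tK}}{h_K}\,d\omega_K$$

has a nonnegative derivative. This function tends to $0$ as $t\to\infty$. The log-Minkowski inequality is the statement that its value at $t=0$ is at most $0$.

### 4.2 An ordering of cone-volume measures

Because Theorem 6 allows any interior origin, we can apply it to auxiliary bodies that are not centered. This gives a family of inequalities.

**Corollary 7.** *Let $K,L\in\mathcal K$, and let $g$ be operator monotone on $(0,\infty)$. Then*

$$\int g(h_L/h_K)\,d\omega_L\le\int g(h_L/h_K)\,d\omega_K .$$

*This applies to $g=\log$ and to $g(t)=t^p/p$ with $0<|p|\le1$. For $n\ge2$ and $|p|>1$, the inequality with $g(t)=t^p/p$ fails for some origin-symmetric polytopes.*

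*Proof.* The cases $g(t)=-1/t$ and $g(t)=t$ are Theorem 6 for the pairs $(K,L)$ and $(L,K)$.

Next, let $\varphi=h_Kh_L/(h_K+h_L)$, and let $M=\{x:x\cdot u\le\varphi(u)\text{ for all }u\in S^{n-1}\}$. Then $M\in\mathcal K$ and $h_M\le\varphi$. Equality holds $S_M$-almost everywhere (Schneider, 2014, Section 7.5), and hence $\omega_M$-almost everywhere. Theorem 6 for the pairs $(M,K)$ and $(M,L)$ gives

$$
1=\int\Big(\frac{h_M}{h_K}+\frac{h_M}{h_L}\Big)d\omega_M\le\int\frac{h_L}{h_K+h_L}\,d\omega_K+\int\frac{h_K}{h_K+h_L}\,d\omega_L .
$$

This is the claim for $g(t)=t/(1+t)$. Replacing $L$ by $L/s$ gives it for $t/(s+t)$, and so for $-1/(s+t)$, for every $s>0$. By Loewner's theorem (Bhatia, 1997, Chapter V),

$$g(t)=c+c't+\int_{[0,\infty)}\Big(\frac{s}{1+s^2}-\frac1{s+t}\Big)\,d\pi(s)$$

with $c'\ge0$ and $\pi\ge0$. Integration in $s$ proves the first assertion.

For the last assertion, we may assume that $p>1$, by exchanging $K$ and $L$. Take $L=[-1,1]^2$ and

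$$K=\{|x_1|\le1,\ |x_2|\le2,\ |x_1+x_2|\le3-\varepsilon\}.$$

On the three pairs of normals of $K$, the ratio $h_L/h_K$ equals $1$, $1/2$ and $2/(3-\varepsilon)$. The masses of $\omega_K$ there are $4-\varepsilon$, $4-2\varepsilon$ and $3\varepsilon-\varepsilon^2$, each divided by $8-\varepsilon^2$. The masses of $\omega_L$ are $1/2$, $1/2$ and $0$. Hence

$$
\int(h_L/h_K)^p\,(d\omega_K-d\omega_L)=\frac\varepsilon8\Big(3\big(\tfrac23\big)^p-1-2\big(\tfrac12\big)^p\Big)+O(\varepsilon^2).
$$

The leading term is negative by strict convexity of $t^p$. For $n>2$, take the product of both bodies with $[-1,1]^{n-2}$. ∎

### 4.3 The Gauss curvature flow

Gage's original application extends to every dimension. Let $\sigma$ be the surface measure on $S^{n-1}$, and let $B^n$ be the unit ball. Put $w(K)=\int h_K\,d\sigma$, which is a constant multiple of the mean width.

**Corollary 8.** *Let $n\ge2$, and let $K\subset\mathbb R^n$ be a smooth convex body with Gauss curvature $G>0$. Then*

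$$\int_{\partial K}G^2\,d\mathcal H^{n-1}\ge\frac{|B^n|\,w(K)}{|K|}.$$

*Consequently, $w(K_t)^n/|K_t|$ is non-increasing along any smooth, strictly convex solution of the Gauss curvature flow $\partial_th=-G$.*

*Proof.* Both sides are translation invariant, so assume that $K$ is centered. Regard $G$ as a function of the normal. Then $dS_K=G^{-1}d\sigma$, and the left side equals $\int G\,d\sigma$. Cauchy–Schwarz and Equation 1 with $L=B^n$ give

$$
w(K)^2\le\int G\,d\sigma\int h_K^2\,dS_K\le\frac{|K|\,w(K)}{|B^n|}\int G\,d\sigma .
$$

Along the flow, $dw/dt=-\int G\,d\sigma$ and $d|K_t|/dt=-n|B^n|$. The derivative of $\log(w^n/|K_t|)$ is therefore at most zero. ∎

For $n=2$, this is Gage's bound $\int G^2ds\ge\pi\times\text{perimeter}/\text{area}$.

## 5 Concluding remarks

We have shown that Gage's inequality holds in every dimension, with the centroid as origin, and that it is the endpoint of a family of comparisons between cone-volume measures.

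### 5.1 The choice of gains

The gains in Equation 5 do two jobs. They make the covariation of $\int\nabla V_j\,d\mu_t$ with $b_t$ the trace of $N_j$, and its covariation with $a_t$ the trace of $N_j$ against a matrix that is self-adjoint for the current covariance. These are exactly the two quantities that Theorem 1 controls. They also make the accumulated precisions $C_0$ and $C_2$ part of a matrix moment sequence $C_0,\dots,C_3$. This lets the Gaussian factors created by the localization be treated like the original summands.

Theorem 1 is applied to the first law only, and the second law enters the choice of $M$ through its covariance alone. This is why an estimate about a single measure can compare two bodies that are far apart.

### 5.2 Limitations

The argument rests on Theorem 1, so it does not give a proof of the log-Minkowski inequality that is independent of the moment-measure method. We have also not classified the equality cases of Equation 2. The products in Section 2.1 are the natural candidates. Lemma 3 uses two-sided Hessian bounds, which degenerate in the passage to convex bodies, so a classification would need a separate argument.

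## References

Bhatia, R. (1997). *Matrix Analysis*. Springer.

Böröczky, K. J., Lutwak, E., Yang, D. and Zhang, G. (2012). The log-Brunn–Minkowski inequality. *Adv. Math.* 231, 1974–1997.

Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22, 366–389.

Cordero-Erausquin, D. and Klartag, B. (2015). Moment measures. *J. Funct. Anal.* 268, 3834–3866.

Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23, 532–569.

Eldan, R., Mikulincer, D. and Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Probab.* 48, 2494–2524.

Fathi, M. (2019). Stein kernels and moment maps. *Ann. Probab.* 47, 2172–2185.

Gage, M. E. (1983). An isoperimetric inequality with applications to curve shortening. *Duke Math. J.* 50, 1225–1229.

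Gage, M. E. (1993). Evolving plane curves by curvature in relative geometries. *Duke Math. J.* 72, 441–466.

Green, M. and Osher, S. (1999). Steiner polynomials, Wulff flows, and some new isoperimetric inequalities for convex plane curves. *Asian J. Math.* 3, 659–676.

Klartag, B. and Lehec, J. (2025). Thin-shell bounds via parallel coupling. Preprint.

Lee, Y. T. and Vempala, S. (2017). Eldan's stochastic localization and the KLS hyperplane conjecture: an improved lower bound for expansion. *Proc. FOCS*, 998–1007.

Liu, Y., Lu, X., Sun, Q. and Yang, K. (2026). A proof of Dar's conjecture. arXiv:2612.29265.

Liu, Y., Sun, Q. and Xiong, G. (2026). The centered logarithmic Brunn–Minkowski inequality. arXiv:2610.10152.

OpenAI (2026). The logarithmic Brunn–Minkowski conjecture. Preprint, September 23.

Schneider, R. (2014). *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed. Cambridge University Press.

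Xi, D. and Leng, G. (2016). Dar's conjecture and the log-Brunn–Minkowski inequality. *J. Differential Geom.* 103, 145–189.

## Appendix A: Limits for the smoothed polytopes

Here we verify the limits used in the proof of Theorem 6. Write $\xi=\xi_K$ and $\|x\|_K=\max_jv_j\cdot x$, so that $\|x\|_K\ge c|x|$ for some $c>0$. Up to normalization, $X_k$ has density

$$
\rho_k(x)=e^{\xi\cdot x-|x|^2/k}\prod_j\big(1+e^{k(v_j\cdot x-1)}\big)^{-1}.
$$

Define the envelope

$$E_k(x)=\exp\Big(\xi\cdot x-\frac k2(\|x\|_K-1)_+\Big).$$

For large $k$, we have $\rho_k\le E_k\le Ae^{-|x|}$, with $A$ independent of $k$. Also $\rho_k\to e^{\xi\cdot x}1_K$ almost everywhere. By dominated convergence, the total mass and the first two moments converge. In particular, $\bar x_k\to0$ and $\mathbb E|X_k|^2$ is bounded.

Since $ge^{-g}\le e^{-g/2}$ for $g\ge0$, we have $g_k(v_j\cdot x-1)\rho_k(x)\le E_k(x)$. The left side tends to zero off $\partial K$. This gives the first limit in Equation 12.

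For the other two limits, write $x=y+(s/k)\,v_j/|v_j|^2$, with $y$ in the hyperplane $H=\{v_j\cdot y=1\}$. Then

$$
\int g_k'(v_j\cdot x-1)\rho_k\,dx=\frac1{|v_j|}\int_{\mathbb R}\int_H\frac{e^s}{(1+e^s)^2}\;e^{\xi\cdot x-|x|^2/k}\prod_{i\ne j}\big(1+e^{k(v_i\cdot x-1)}\big)^{-1}d\mathcal H^{n-1}(y)\,ds .
$$

The integrand is at most $e^{-|s|/2}E_k(x)$, and hence at most $Ae^{-|s|/4-|y|}$ for large $k$. For almost every $y$, it converges to $e^s(1+e^s)^{-2}e^{\xi\cdot y}1_{F_j}(y)$, where $F_j=K\cap H$. The function of $s$ integrates to one. After normalization, the limit is

$$|v_j|^{-1}\int_{F_j}p_K\,d\mathcal H^{n-1}=q_j .$$

Inserting the factor $v_j\cdot x=1+s/k$ changes neither the domination nor the limit. This completes the proof of Equation 12.
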